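\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage{lmodern}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\sq}{\operatorname{sq}}
\newcommand{\Kl}{\operatorname{Kl}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title{Additive twists of sums of Kloosterman sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $m$ and $n$ be fixed nonzero integers. It is known that there is cancellation among the Kloosterman sums $S(m,n;c)$ as the modulus $c$ varies, also in the presence of a periodic weight. We prove that
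$\sum_{c\le x}c^{-1/2}S(m,n;c)e(\alpha c)\ll x^{\frac{85}{86}+\epsilon}$
uniformly for all real $\alpha$. This saves a power of $x$ over Weil's bound, and it settles the case of rotations in the analogue of Sarnak's conjecture for Kloosterman sums with varying modulus. The main new ingredient is an estimate for correlations of Kloosterman fractions at shifted lattice points.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of the main result.}
Write $e(t)=e^{2\pi it}$. We fix nonzero integers $m$ and $n$, and for $c\ge1$ we put
\[S(m,n;c)=\sum_{\substack{d\bmod c\\ \gcd(d,c)=1}}e\left(\frac{m\overline d+nd}{c}\right),\qquad \Kl(c)=\frac{S(m,n;c)}{\sqrt c}.\]
A bar always means the inverse modulo the denominator. The numbers $\Kl(c)$ are real, and Weil's bound gives $\Kl(c)\ll c^{\epsilon}$. Little can be gained by averaging absolute values: for $m=n=1$ Fouvry and Michel \cite{FM} proved that
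\begin{equation}\frac{x}{\log x}\ll\sum_{c\le x}|\Kl(c)|\ll x(\log x)^{\frac{8}{3\pi}-1+\epsilon}.\label{FM}\end{equation}
On the other hand, Kuznetsov \cite{Ku} showed for positive $m,n$ that $\sum_{c\le x}\Kl(c)\ll x^{2/3+\epsilon}$.

El Abdalaoui, Shparlinski and Steiner \cite{ESS} proposed analogues for $\Kl(c)$ of the conjectures of Sarnak and Chowla on the M\"obius function. In particular, one expects that $\sum_{c\le x}\xi(c)\Kl(c)$ is of smaller order than the sum in \eqref{FM} for every bounded sequence $\xi$ of low complexity, and one would like to save a power of $x$. For periodic $\xi$ this is known by the work of Blomer and Mili\'cevi\'c \cite{BM} and Steiner \cite{St}.

The first nonperiodic case is $\xi(c)=e(\alpha c)$ with irrational $\alpha$, which for the M\"obius function is Davenport's theorem. Here the spectral method meets a barrier. If $\alpha=b/r+\beta$, then even for a smoothed sum, and in the absence of exceptional eigenvalues, it leads to the bound
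\begin{equation}x^{\frac12+\epsilon}r(1+|\beta|x),\label{spec}\end{equation}
see the discussion in \cite[Section 1]{BM}. Let $\alpha$ be any irrational number, and let $x$ be the square of the denominator of one of its convergents. Then \eqref{spec} is $\gg x$ for every choice of $b/r$, so it is no better than Weil's bound. As far as we know, no power saving was known for $\alpha=\sqrt2$, say.

We prove a power saving which holds for all $\alpha$ at once.

\begin{theorem}\label{thm:main}
Let $m,n$ be nonzero integers and let $\epsilon>0$. Then for every $x\ge1$ and every real $\alpha$ we have
\[\sum_{c\le x}\frac{S(m,n;c)}{\sqrt c}\,e(\alpha c)\ll_{m,n,\epsilon}x^{\frac{85}{86}+\epsilon}.\]
The implied constant does not depend on $\alpha$.
\end{theorem}

\begin{corollary}\label{cor}
{\rm (i)} Uniformly for real $\alpha$ and arcs $I\subseteq\RR/\ZZ$ we have
\[\sum_{c\le x,\ \alpha c\in I}\Kl(c)\ll_{m,n,\epsilon}x^{\frac{85}{86}+\epsilon}.\]
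In particular, this bound holds for the sum over any Beatty sequence.

{\rm (ii)} Let $m=n=1$. Let $T:X\to X$ be a rotation of a compact abelian group or a Sturmian shift, let $x_0\in X$, and let $f$ be continuous on $X$. Then
\[\sum_{c\le x}f(T^cx_0)\Kl(c)=o\Big(\sum_{c\le x}|\Kl(c)|\Big).\]

{\rm (iii)} We have the following averaged estimate of Chowla type:
\[\sum_{h\in\ZZ}\Big|\sum_{1\le c,\,c+h\le x}\Kl(c)\Kl(c+h)\Big|^2\ll_{m,n,\epsilon}x^{3-\frac1{43}+\epsilon}.\]
\end{corollary}

For integers $q\ne0$ and $a$ define
\[\kappa_n(q,a)=e\left(\frac{n\overline a}{q}\right)\ \text{ if }\gcd(q,a)=1,\qquad \kappa_n(q,a)=0\ \text{ otherwise}.\]
We regard $\kappa_n$ as a function of the lattice point $v=(q,a)$. The saving in Theorem \ref{thm:main} comes from the following result.

\begin{theorem}\label{thm:corr}
Let $n\neq0$, $1\le Q\le L$ and $h\in\ZZ^2\setminus\{0\}$. Let $\Omega$ be a convex subset of a square of side $Q$, and assume that $\Omega$ and $\Omega+h$ lie in $[1,L]^2$. Then
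\[\sum_{v\in\Omega\cap\ZZ^2}\kappa_n(v)\overline{\kappa_n(v+h)}\ll_{n,\epsilon}QL^{\frac{10}{11}+\epsilon}.\]
\end{theorem}

\begin{remark}
For $Q=L$ this saves $L^{1/11}$ over the trivial bound. It is essential for us that $h$ may be as large as $L$.
\end{remark}

\begin{remark}
The exponent in Theorem \ref{thm:main} should presumably be $1/2$. By Parseval's identity and \eqref{FM} it cannot be smaller when $m=n=1$. Our argument uses the linearity of the phase, and the conjecture for general sequences of zero entropy remains open.
\end{remark}

\subsection{Outline of the proof.}
Let $L$ be slightly larger than $\sqrt x$, and let $V=x/L$. We approximate $\alpha$ by a fraction with denominator $r\le L$.

If $r\le V$, a bound of the shape \eqref{spec} is enough. We need it for all moduli $r$, with the correct dependence on both $r$ and $\beta$, and with control of the exceptional eigenvalues. We prove such a bound by the resolvent method of Goldfeld and Sarnak \cite{GS} and a density argument of a standard type (compare \cite{H}).

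The main case is $V<r\le L$. Locating $d/c$ between two consecutive Farey fractions of order $L$ we write $c=yq+zq'$, and the sum of $S(m,n;c)e(\alpha c)$ becomes essentially
\[\sum_{y,z\asymp V}\ \sum_{q,q'\asymp L}\kappa_m(z,y)\kappa_n(q,q')e\left(\alpha(yq+zq')\right).\]
Bilinear forms obtained by factoring in $\SL_2(\ZZ)$ were used by Bourgain and Kontorovich \cite{BK} for Zaremba's conjecture. We apply Cauchy's inequality in $y,z$. The diagonal gives $xV$, which is smaller than $x^{3/2}$. The remaining terms are the correlations in Theorem \ref{thm:corr}, and any power saving for them improves on Weil's bound.

For fixed $q$ such a correlation is an exponential sum of length about $L$ to a modulus of size about $L^2$, so completion just fails. However, $\kappa_n$ is almost invariant under a change of basis of $\ZZ^2$. We may therefore sum along lines of any primitive direction $u$ of small height, and then $\det(u,v)$ takes the role of $q$. For all but a proportion $L^{-\delta}$ of the points $v$ there are many $u$ for which $\det(u,v)$ has a prime factor of a prescribed size. On these lines Heath-Brown's $q$-analogue of van der Corput's method \cite{HB} applies. We pass to these lines by a variance estimate in the manner of Tur\'an. The idea of obtaining convenient moduli at the cost of an $L^2$-error is also familiar from Jutila's circle method \cite{J}.

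\section{Reduction to a smoothed sum}

Fix a smooth function $w$ supported in $[1,4]$ such that $w(t)=t^{-1/2}$ for $2\le t\le3$, and let
\[\Sigma(\alpha):=\sum_{c}S(m,n;c)\,w\left(\frac cx\right)e(\alpha c).\]
We assume that $x$ is large, and we put
\begin{equation}L=\lfloor x^{22/43}\rfloor,\qquad V=\frac xL\asymp x^{21/43}.\label{LV}\end{equation}
We will show that
\begin{equation}\Sigma(\alpha)\ll x^{1+\epsilon}V\quad\text{uniformly for }\alpha\in\RR.\label{goal}\end{equation}
For any interval $I\subseteq[2x,3x]$ we have
\[\sum_{c\in I}\Kl(c)e(\alpha c)=\frac1{\sqrt x}\int_0^1\Sigma(\alpha+\theta)\sum_{k\in I}e(-k\theta)\,d\theta.\]
The last sum has $L^1$-norm $O(\log x)$. Hence \eqref{goal} bounds the left-hand side by $x^{1/2+2\epsilon}V\asymp x^{85/86+2\epsilon}$. Splitting $[1,x]$ into $O(\log x)$ intervals of this type, we see that Theorem \ref{thm:main} follows from \eqref{goal}.

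\section{Proof of the estimate for the smoothed sum}

\subsection{Notation and standard estimates.}
Implied constants may depend on $m$, $n$, $w$ and $\epsilon$, and the value of $\epsilon$ may change from line to line. We write $\|t\|$ for the distance from $t$ to $\ZZ$, and $\det(u,v)=u_1v_2-u_2v_1$. For $k\ne0$ let $\sq(k)$ be the largest squarefull divisor of $|k|$. There are $O(\sqrt y)$ squarefull numbers up to $y$.

We use Weil's bound in two forms. The first one is
\begin{equation}S(a,b;c)\ll\gcd(a,b,c)^{1/2}c^{1/2+\epsilon},\label{weil1}\end{equation}
see \cite[Corollary 11.12]{IK}. The second one (see \cite{MM}) states that for a prime $p\nmid ag$ and any integer $k$ we have
\begin{equation}\Big|\sum_{\substack{t\bmod p\\ t\not\equiv0,-g}}e\Big(\frac{a(\overline{t+g}-\overline t)+kt}{p}\Big)\Big|\le4\sqrt p.\label{weil2}\end{equation}
If $g$ is a function on $\ZZ$ with period $M$, $I$ is a set of $N$ consecutive integers and $\theta$ is real, then the finite Fourier expansion of $g$ gives
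\begin{equation}\sum_{t\in I}g(t)e(\theta t)\ll\Big(\frac NM+\log 2M\Big)\max_{k}\Big|\sum_{t\bmod M}g(t)e\Big(\frac{kt}M\Big)\Big|.\label{compl}\end{equation}
Finally, if $\gcd(b,r)=1$ and $|\alpha-b/r|\le r^{-2}$, then for $Q,Y\ge1$ we have Vinogradov's estimate (see \cite[Chapter 13]{IK})
\begin{equation}\sum_{|h|\le Q}\min\left(Y,\|\alpha h\|^{-1}\right)\ll\Big(1+\frac Qr\Big)(Y+r\log2r).\label{vino}\end{equation}

\subsection{Kloosterman fractions along a lattice line.}
In this subsection and in the next one $L$ is an arbitrary large number, and
\[U:=L^{1/11}.\]

\begin{lemma}\label{lem:line}
Let $\ell,\ell'$ be integers with $L<|\ell|,|\ell'|\le2UL$. Assume that there is a prime $U^4<p\le2U^4$ with $p\mid\ell$ and $p^2\nmid\ell$. Then for any integer $t_0$ and any set $I$ of $O(U^{10})$ consecutive integers we have
\[\sum_{t\in I}\kappa_n(\ell,t)\overline{\kappa_n(\ell',t+t_0)}\ll U^{9+\epsilon}\left(\sq(\ell')\gcd(\ell',n\ell)\right)^{1/4}.\]
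\end{lemma}

\begin{proof}
Write $|\ell|=p\ell_0$, so that $\ell_0\le2U^8$. By the Chinese remainder theorem $\kappa_n(\ell,t)=a(t)G(t)$, where $a$ has period $\ell_0$, $G$ has period $p$, and $|a|,|G|\le1$. Let $g(t)=G(t)\overline{\kappa_n(\ell',t+t_0)}$ for $t\in I$, and $g(t)=0$ otherwise. With $J=\lceil U^2\rceil$ our sum equals
\[\frac1J\sum_ta(t)\sum_{j=1}^Jg(t+j\ell_0).\]
Only $O(U^{10})$ values of $t$ contribute here. By Cauchy's inequality the square of its absolute value is
\begin{equation}\ll U^8\Big(U^{10}+\sum_{1\le j<J}|T_j|\Big),\qquad T_j:=\sum_tg(t+j\ell_0)\overline{g(t)}.\label{vdc}\end{equation}

We expand $G(t+j\ell_0)\overline{G(t)}$ in additive characters modulo $p$. By Parseval's identity, the absolute values of the coefficients have sum at most $\sqrt p$. Then \eqref{compl} gives
\[T_j\ll\sqrt p\,(\log L)\max_k\Big|\sum_{t\bmod\ell'}\overline{\kappa_n(\ell',t+j\ell_0)}\,\kappa_n(\ell',t)\,e\Big(\frac{kt}{\ell'}\Big)\Big|.\]
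Write $|\ell'|=\ell_1\ell_2$, where $\ell_1$ is the product of the primes which divide $\ell'$ exactly once and do not divide $nj\ell_0$. Then
\[\ell_2\le\sq(\ell')\gcd(\ell',n\ell)\gcd(\ell',j).\]
We factor the complete sum, use \eqref{weil2} at the primes dividing $\ell_1$, and estimate trivially modulo $\ell_2$. This bounds the complete sum by $L^\epsilon(|\ell'|\ell_2)^{1/2}$. Since $p|\ell'|\ll U^{16}$ and $\sum_{j<J}\gcd(\ell',j)\ll JL^\epsilon$, we obtain
\[\sum_{1\le j<J}|T_j|\ll U^{10+\epsilon}\left(\sq(\ell')\gcd(\ell',n\ell)\right)^{1/2}.\]
Inserting this in \eqref{vdc} completes the proof.
\end{proof}

\subsection{Averaging over the directions.}

\begin{proof}[Proof of Theorem \ref{thm:corr}]
Denote the sum by $C$. Since $C\ll Q^2$, we may assume that $L$ is large, $Q\ge U^{10}$, and $\Omega$ is nonempty. We have to show that $C\ll QL^{1+\epsilon}/U$.

Let $\mathcal U$ be the set of primitive vectors $u\in\ZZ^2\cap[U,2U]^2$ with $\det(u,h)\ne0$. The last condition excludes at most one vector, so $|\mathcal U|\asymp U^2$. Let $\mathcal P$ be the set of primes in $(U^4,2U^4]$. Put
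\[\omega(v):=\left|\{(u,p)\in\mathcal U\times\mathcal P:\ p\mid\det(u,v)\}\right|,\qquad\mu:=|\mathcal U|\sum_{p\in\mathcal P}\frac1p\asymp\frac{U^2}{\log L}.\]
The condition $p\mid\det(u,v)$ defines a sublattice of $\ZZ^2$ of index $p$. The lattices belonging to two different pairs $(u,p)$ and $(u',p')$ intersect in a lattice of index $pp'$. For $p=p'$ this is because $0<|\det(u,u')|\le4U^2<p$.

Let $\mathcal S$ be a square of side $Q$ containing $\Omega$. A sublattice of $\ZZ^2$ of index $N$ has $Q^2/N+O(Q)$ points in $\mathcal S$, with an absolute implied constant. Expanding the square we get
\[\sum_{v\in\mathcal S\cap\ZZ^2}(\omega(v)-\mu)^2\ll\mu Q^2+Q|\mathcal U|^2|\mathcal P|^2\ll U^2Q^2+U^{12}Q\ll U^2Q^2.\]
Hence, by Cauchy's inequality,
\[C=\frac1\mu\sum_{u\in\mathcal U}\sum_{p\in\mathcal P}\ \sum_{\ell\equiv0\ (\mathrm{mod}\ p)}C_{u,\ell}+O\Big(\frac{Q^2\log L}{U}\Big),\]
where $C_{u,\ell}$ is the part of $C$ with $\det(u,v)=\ell$. So it is enough to prove for each $u\in\mathcal U$ that
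\begin{equation}\sum_{p\in\mathcal P}\ \sum_{\ell\equiv0\ (\mathrm{mod}\ p)}|C_{u,\ell}|\ll\frac{QL^{1+\epsilon}}U.\label{oneu}\end{equation}

Fix $u$, and write $D=\det(u,h)$ and $\ell'=\ell+D$. We have $0<|D|\le4UL$. We consider only those $\ell$ for which the sum $C_{u,\ell}$ is nonempty. They lie in an interval of length $O(QU)$ and satisfy $|\ell|,|\ell'|\le2UL$. Each $C_{u,\ell}$ has $O(Q/U)$ terms. The contribution of $\ell=0$ to \eqref{oneu} is $O(U^3Q)$, which is acceptable. Every other $\ell$ has $O(1)$ prime factors in $\mathcal P$.

Call $\ell$ bad if
\[\min(|\ell|,|\ell'|)\le L,\quad\text{or}\quad\max(\sq(\ell),\sq(\ell'))>U^2,\quad\text{or}\quad\gcd(\ell',nD)>U,\]
and good otherwise. Each of the three conditions holds for $O(L^{1+\epsilon})$ values of $\ell$. Thus the bad $\ell\ne0$ contribute $O(QL^{1+\epsilon}/U)$ to \eqref{oneu}.

Now let $\ell$ be good and divisible by some $p\in\mathcal P$. Then $p^2\nmid\ell$. Choose $u^*\in\ZZ^2$ with $\det(u,u^*)=1$, and write
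\[v=tu+\ell u^*,\qquad h=t_0u+Du^*.\]
By convexity, $t$ runs in $C_{u,\ell}$ over a set $I$ of $O(Q/U)$ consecutive integers. The vector $v$ is primitive if and only if $\gcd(t,\ell)=1$. In this case choose $v^*=t^*u+\ell^*u^*\in\ZZ^2$ such that
\[\det(v^*,v)=v_1^*v_2-v_2^*v_1=t^*\ell-\ell^*t=1.\]
Then $\ell v^*-\ell^*v=u$, and the first coordinate of this identity gives
\[\frac{\overline{v_2}}{v_1}\equiv\frac{v_1^*}{v_1}=\frac{\ell^*}{\ell}+\frac{u_1}{v_1\ell}\equiv-\frac{\overline t}{\ell}+\frac{u_1}{v_1\ell}\pmod1.\]
Therefore $\kappa_n(v)=\kappa_{-n}(\ell,t)+O(U/L)$. In the same way we get $\kappa_n(v+h)=\kappa_{-n}(\ell',t+t_0)+O(U/L)$. The error terms contribute $O(1)$ to $C_{u,\ell}$. Since $\gcd(\ell',n\ell)=\gcd(\ell',nD)$, Lemma \ref{lem:line} shows that
\[C_{u,\ell}\ll U^{9+\epsilon}\left(\sq(\ell')^{1/2}+\gcd(\ell',nD)^{1/2}\right).\]
The sum of the last factor over the good $\ell$ is
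\[\ll\sum_{\substack{f\le U^2\\ f\text{ squarefull}}}f^{1/2}\,\frac{QU}f+\sum_{\substack{g\le U\\ g\mid nD}}g^{1/2}\,\frac{QU}g\ll QUL^\epsilon.\]
So the good $\ell$ contribute $O(QU^{10}L^\epsilon)$. As $U^{10}=L/U$, this proves \eqref{oneu}, and with it the theorem.
\end{proof}

\subsection{Passing to a bilinear form.}
From now on $L$ and $V$ are given by \eqref{LV}.

\begin{lemma}\label{lem:farey}
We have $\Sigma(\alpha)=B^+(\alpha)+B^-(\alpha)+O(L^2\log x)$, where
\[B^\pm(\alpha):=\sum_{\substack{1\le q<q'\le L\\ q+q'>L}}\ \sum_{y,z\ge1}\kappa_{\pm n}(q,q')\,\kappa_{\pm m}(z,y)\,w\left(\frac cx\right)e(\alpha c),\]
and $c$ abbreviates $yq+zq'$.
\end{lemma}

\begin{proof}
Let $c\ge x$, $0<d<c$ and $\gcd(c,d)=1$. Since $c>L$, the number $d/c$ lies strictly between two consecutive Farey fractions $b/q<b'/q'$ of order $L$. We have $b'q-bq'=1$. The consecutive pairs in $[0,1]$ correspond bijectively to the coprime pairs $(q,q')$ with $1\le q,q'\le L<q+q'$. The reduced fractions $d/c$ between $b/q$ and $b'/q'$ are given, each exactly once, by
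\[(d,c)=y(b,q)+z(b',q'),\qquad y,z\ge1,\quad\gcd(y,z)=1.\]
From $dq-bc=z$ and $bq'\equiv-1\pmod q$ we get
\begin{equation}\frac dc\equiv-\frac{\overline{q'}}{q}+\frac z{qc}\pmod1.\label{f1}\end{equation}
Choose integers with $zy_0-yz_0=1$, and put $(d_0,c_0)=y_0(b,q)+z_0(b',q')$. Then $dc_0-cd_0=1$ and $zc_0-z_0c=q$. Hence
\begin{equation}\frac{\overline d}c\equiv\frac{c_0}c\equiv-\frac{\overline y}{z}+\frac q{zc}\pmod1.\label{f2}\end{equation}

We have $q\ne q'$. The substitution $d\mapsto c-d$ interchanges $q$ and $q'$, and it conjugates $e((m\overline d+nd)/c)$. So we may restrict the summation to $q<q'$, provided that we take both $(m,n)$ and $(-m,-n)$.

It remains to estimate the cost of dropping the last terms in \eqref{f1} and \eqref{f2}. We have $c\ge x$, $y\le4x/q$, $z\le4x/q'$ and $z/c\le1/q'$. For given $q$ there are at most $q$ values of $q'$, and $q'>L/2$. Hence the cost is
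\[\ll\sum_{q,q'}\Big(\frac{x^2}{(qq')^2}+\log x\Big)\ll(V^2+L^2)\log x.\]
Since $V\le L$, this is as claimed.
\end{proof}

\subsection{The case of a large denominator.}

\begin{lemma}\label{lem:minor}
Let $\gcd(b,r)=1$, $V<r\le L$ and $|\alpha-b/r|\le r^{-2}$. Then $\Sigma(\alpha)\ll x^{1+\epsilon}V$.
\end{lemma}

\begin{proof}
The error term in Lemma \ref{lem:farey} is acceptable. The two signs are treated in the same way, so we consider $B^+(\alpha)$. For $Q=2^{-j}L\ge1$ with $j\ge0$ let
\[\Omega_Q=\{(q,q')\in[1,L]^2:\ Q/2<q\le Q,\ q<q',\ q+q'>L\}.\]
This is a convex subset of $[0,Q]\times[L-Q,L]$. If $(q,q')\in\Omega_Q$ and $w(c/x)\neq0$, then
\[y\le Y:=8x/Q,\qquad z\le Z:=8V.\]
Note that $Z\le Y$. We impose these two conditions, and then write $w(c/x)=\int\widehat w(\lambda)e(\lambda c/x)\,d\lambda$. There are $O(\log x)$ values of $Q$, and $\widehat w$ decays rapidly. So it is enough to show for $\alpha'=\alpha+\lambda/x$ that
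\[B_Q:=\sum_{(q,q')\in\Omega_Q}\ \sum_{y\le Y}\sum_{z\le Z}\kappa_n(q,q')\kappa_m(z,y)e\left(\alpha'(yq+zq')\right)\]
is $\ll(1+|\lambda|)x^{1+\epsilon}V$.

Assume first that $Q\le V$. For fixed $q$ and $z$ the sum over $q'$ and $y$ is a product of two sums, and $q'$ runs over at most $q$ consecutive integers. Applying \eqref{compl} and \eqref{weil1} to both factors we get
\[B_Q\ll x^\epsilon\sum_{q\le Q}\sum_{z\le Z}q^{1/2}\,\frac Yz\,z^{1/2}\ll x^{1+\epsilon}(QV)^{1/2}\le x^{1+\epsilon}V.\]

Now let $V<Q\le L$. We apply Cauchy's inequality in $y,z$, expand the square, and sum over $y$ and $z$. This gives
\[|B_Q|^2\le YZ\sum_{|h_1|,|h_2|\le Q}|C(h)|\min\Big(Y,\frac1{\|\alpha'h_1\|}\Big)\min\Big(Z,\frac1{\|\alpha'h_2\|}\Big),\]
where $h=(h_1,h_2)$ and
\[C(h)=\sum_{v\in\Omega_Q\cap(\Omega_Q-h)\cap\ZZ^2}\kappa_n(v)\overline{\kappa_n(v+h)}.\]
The term $h=0$ contributes $\ll(YZQ)^2\ll x^2V^2$. For $h\ne0$ we have $C(h)\ll QL^{10/11+\epsilon}$ by Theorem \ref{thm:corr}.

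For $|k|\le Q$ we have $|(\alpha'-\alpha)k|\le8|\lambda|/Y$, and therefore
\[\min\left(Y,\|\alpha'k\|^{-1}\right)\ll(1+|\lambda|)\min\left(Y,\|\alpha k\|^{-1}\right).\]
By \eqref{vino}, the sum of this over $|k|\le Q$ is
\[\ll(1+|\lambda|)\Big(\frac xr+Q+Y+r\Big)\log x\ll(1+|\lambda|)L\log x.\]
Here we used $V<r\le L$ and $V<Q\le L$. Since $Z\le Y$, the same bound applies to the sum over $h_2$. We conclude that
\begin{align*}
|B_Q|^2&\ll x^2V^2+(1+|\lambda|)^2x^\epsilon\,YZ\,L^2\,QL^{10/11}\\
&\ll(1+|\lambda|)^2x^{2+\epsilon}\left(V^2+L^{21/11}\right).
\end{align*}
By \eqref{LV} we have $L^{21/11}\asymp V^2$, and the proof is complete.
\end{proof}

\subsection{Poincar\'e series.}
In the next three subsections $b$ and $r$ are coprime integers with $r\ge1$, and all estimates are uniform in $b$ and $r$. Let $\Gamma=\SL_2(\ZZ)$, let $T=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$, and let $\Gamma_\infty$ be generated by $\pm T$. We write $\gamma=\left(\begin{smallmatrix}a&*\\c&d\end{smallmatrix}\right)$ for the elements of $\Gamma$, $z=t+iy$ for the points of the upper half plane $\HH$, and $d\nu=y^{-2}\,dt\,dy$.

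Let $W$ be the Hilbert space with orthonormal basis $\delta_v$, where $v$ runs over the column vectors in $(\ZZ/r\ZZ)^2$. The formula $\rho(\gamma)\delta_v=\delta_{\gamma v}$ defines a unitary representation of $\Gamma$. The unit vectors
\[\xi=\frac1r\sum_ve\Big(\frac{bv_2}r\Big)\delta_v,\qquad\eta=\delta_{(1,0)}\]
are fixed by $\rho(T)$. Directly from the definitions we have
\begin{equation}\langle\xi,\rho(\gamma)\eta\rangle=\frac1re\Big(\frac{bc}r\Big),\qquad\langle\xi,\rho(\gamma)\xi\rangle=\langle\eta,\rho(\gamma)\eta\rangle=\mathbf 1_{\Gamma_1(r)}(\gamma),\label{coef}\end{equation}
where $\Gamma_1(r)$ is defined by $c\equiv0$, $d\equiv1\pmod r$. For $k\in\{0,1\}$ let $W_k$ be the subspace on which $\rho(-1)$ acts as $(-1)^k$, and let $\xi_k,\eta_k$ be the projections of $\xi,\eta$ to $W_k$. For $T$-fixed vectors $\zeta,\zeta'\in W_k$ put
\[S_{\zeta,\zeta'}(m,n;c):=\sum_{\substack{d\bmod c\\ \gcd(d,c)=1}}\langle\zeta,\rho(\gamma)\zeta'\rangle\,e\Big(\frac{ma+nd}c\Big),\]
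where $\gamma\in\Gamma$ is any matrix with bottom row $(c,d)$. By \eqref{coef},
\begin{equation}S(m,n;c)\,e\Big(\frac{bc}r\Big)=r\sum_{k=0}^1S_{\xi_k,\eta_k}(m,n;c).\label{encode}\end{equation}

Let $j_\gamma(z)=(cz+d)/|cz+d|$. Let $\mathcal H_k$ be the Hilbert space of functions $F:\HH\to W_k$ which satisfy $F(\gamma z)=j_\gamma(z)^k\rho(\gamma)F(z)$ and are square integrable on $\Gamma\backslash\HH$. The operator
\[\Delta_k=y^2(\partial_t^2+\partial_y^2)-iky\,\partial_t\]
is self-adjoint on $\mathcal H_k$, and its domain contains every smooth $F\in\mathcal H_k$ with $\Delta_kF\in\mathcal H_k$. The spectrum of $-\Delta_1$ lies in $[1/4,\infty)$, because $-\Delta_1-1/4$ is the product of a Maass operator and its adjoint (see \cite[Section 4]{DFI}).

The coordinates of an element of $\mathcal H_0$ are invariant under the principal congruence subgroup of level $r$. So by the theorem of Kim and Sarnak \cite{KS}, the spectrum of $-\Delta_0$ below $1/4$ comes from the constant functions and from finitely many orthonormal eigenfunctions $f_j$, with eigenvalues
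\[\frac14-\theta_j^2,\qquad0<\theta_j\le\frac7{64}.\]
Define $a_j$ by
\[\int_0^1\langle f_j(t+iy),\xi_0\rangle e(-mt)\,dt=a_j\sqrt y\,K_{\theta_j}(2\pi|m|y),\]
and define $a_j'$ in the same way with $\eta_0,n$ in place of $\xi_0,m$.

For a $T$-fixed $\zeta\in W_k$ of norm at most $1$ and a function $\psi$ on $(0,\infty)$ let
\[P_{m,\zeta}[\psi](z):=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma}j_\gamma(z)^{-k}\,\psi(\im\gamma z)\,e(m\re\gamma z)\,\rho(\gamma)^{-1}\zeta.\]
Comparison with the Eisenstein series of $\Gamma$ shows that
\begin{equation}\sup_z\left|P_{m,\zeta}[\psi](z)\right|\ll1\qquad\text{if }|\psi(y)|\le\min(1,y^{3/2}).\label{sup}\end{equation}
Unfolding gives
\begin{equation}\langle F,P_{n,\zeta'}[\phi]\rangle=\int_0^\infty\!\!\int_0^1\langle F(z),\zeta'\rangle\,\overline{\phi(y)}\,e(-nt)\,d\nu.\label{unf}\end{equation}
We take $F=P_{m,\zeta}[\psi]$ here, use $\gamma z=a/c-c^{-2}(z+d/c)^{-1}$ for $c>0$, and replace $z$ by $z-d/c$. We obtain
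\begin{equation}\langle P_{m,\zeta}[\psi],P_{n,\zeta'}[\phi]\rangle=\mathbf 1_{m=n}\langle\zeta,\zeta'\rangle\int_0^\infty\psi\overline\phi\,\frac{dy}{y^2}+\sum_{c\ge1}S_{\zeta,\zeta'}(m,n;c)I(c),\label{inner}\end{equation}
where
\[I(c)=\int_{\HH}\Big(\frac z{|z|}\Big)^{-k}\psi\Big(\frac y{c^2|z|^2}\Big)\overline{\phi(y)}\,e\Big(-\frac{mt}{c^2|z|^2}-nt\Big)\,d\nu.\]

\subsection{The exceptional eigenvalues.}

\begin{lemma}\label{lem:dens}
We have $\sum_j\left(|a_j|^2+|a_j'|^2\right)r^{6\theta_j}\ll r^\epsilon$.
\end{lemma}

\begin{proof}
We treat $a_j$; by \eqref{coef} the proof for $a_j'$ is the same. Let $y_0=r^{-3}$, let $\psi$ be the characteristic function of $[y_0,2y_0]$, and let $P=P_{m,\xi_0}[\psi]$. For bounded $y$ we have $K_\theta(y)\gg y^{-\theta}$ uniformly in $0\le\theta\le1/2$. So \eqref{unf} gives $|\langle f_j,P\rangle|\gg|a_j|y_0^{-1/2-\theta_j}$.

We compute $\|P\|^2$ by \eqref{inner}. The integrand of $I(c)$ vanishes unless $y_0\le y\le2y_0$ and $c|z|\le\sqrt2$. Hence $I(c)\ll(cy_0)^{-1}$, and $I(c)=0$ for $c>2r^3$. By Bessel's inequality,
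\[\sum_j|a_j|^2r^{6\theta_j}\ll1+\sum_{c\le2r^3}\frac{|S_{\xi_0,\xi_0}(m,m;c)|}c.\]
By \eqref{coef} the numerator vanishes unless $r\mid c$, and for such $c$ we have
\[S_{\xi_0,\xi_0}(m,m;c)=\frac12\sum_\pm\ \sum_{\substack{d\bmod c,\ \gcd(d,c)=1\\ d\equiv\pm1\ (\mathrm{mod}\ r)}}e\Big(\frac{m(\overline d+d)}c\Big).\]
Write $c=rc_1c_2$, where $c_1\mid r^\infty$ and $\gcd(c_2,r)=1$. The inner sum is the product of a sum of $c_1$ terms modulo $rc_1$ and a Kloosterman sum modulo $c_2$. By \eqref{weil1} it is $\ll c_1c_2^{1/2+\epsilon}$. So the sum over $c$ is
\[\ll r^{-1+\epsilon}\sum_{c_1\mid r^\infty}\ \sum_{c_2\le2r^2/c_1}c_2^{-1/2}\ll r^\epsilon\sum_{c_1\mid r^\infty}c_1^{-1/2}\ll r^{2\epsilon}.\qedhere\]
\end{proof}

\subsection{The case of a small denominator.}
Write $s=\sigma+i\tau$. For $k\in\{0,1\}$ and $\sigma>1$ let
\[\mathcal Z(s):=\sum_{c\ge1}S_{\xi_k,\eta_k}(m,n;c)\,c^{-2s}.\]
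The series converges absolutely, since $|S_{\xi_k,\eta_k}(m,n;c)|\le c$. The sums over $j$ below are empty if $k=1$.

\begin{lemma}\label{lem:zeta}
We can write $\mathcal Z=\mathcal Z^\flat+\sum_j\mathcal Z_j$, where $\mathcal Z^\flat$ is holomorphic for $\sigma>\frac12$, $\mathcal Z_j$ is holomorphic for $\sigma>\frac12+\theta_j$, and
\begin{align*}
\mathcal Z^\flat(s)&\ll|s|^{1/2}&&\text{for }\tfrac12+\epsilon\le\sigma\le2,\\
\mathcal Z_j(s)&\ll|a_ja_j'|\,|s|^{-1/2}&&\text{for }\tfrac12+\theta_j+\epsilon\le\sigma\le2.
\end{align*}
\end{lemma}

\begin{proof}
We follow the method of \cite{GS}. Put
\[P(s)=P_{m,\xi_k}[y^se^{-y}],\qquad\Phi(s)=P_{n,\eta_k}[y^{\overline s+2}e^{-2\pi|n|y}].\]
We apply \eqref{inner} to these two series, and in $I(c)$ we use
\[\exp\Big(-\frac y{c^2|z|^2}\Big)\,e\Big(-\frac{mt}{c^2|z|^2}\Big)=1+O\Big(\frac1{c^2|z|}\Big).\]
After the substitution $t=yu$, the error term contributes to $I(c)$
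\[\ll c^{-2\sigma-2}\int_{-\infty}^\infty\int_0^\infty(1+u^2)^{-\sigma-\frac12}e^{-2\pi|n|y}\,dy\,du.\]
In the main term we integrate over $y$. We obtain for $\sigma>1$ that
\begin{equation}\langle P(s),\Phi(s)\rangle=G(s)\mathcal Z(s)+E(s).\label{gs}\end{equation}
Here $E(s)$, which includes the first term of \eqref{inner}, is holomorphic for $\sigma>\frac12$ and is $O(1)$ for $\frac12<\sigma\le2$. Further, if $\pm$ is the sign of $n$, then
\begin{align*}
G(s)&=\frac{i^{-k}}{(2\pi n)^2}\int_{-\infty}^\infty(1+iu)^{-s+\frac k2}(1-iu)^{-s-\frac k2}(1\pm iu)^{-2}\,du\\
&=\frac{i^{-k}\,\pi\,4^{-s}\,\Gamma(2s+1)}{(2\pi n)^2\,\Gamma(s\pm\frac k2)\,\Gamma(s+2\mp\frac k2)}
\end{align*}
by Cauchy's beta integral. The function $1/G(s)$ is holomorphic for $\sigma>\frac12$. By Stirling's formula it is $\ll|s|^{1/2}$ for $\frac12+\epsilon\le\sigma\le2$.

Termwise differentiation gives $(\Delta_k+s(1-s))P(s)=A(s)$ for $\sigma>1$, where
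\[A(s)=P_{m,\xi_k}\left[\left((2\pi km-2s)y+(1-4\pi^2m^2)y^2\right)y^se^{-y}\right].\]
The series $A(s)$ and $\Phi(s)$ converge for $\sigma>0$. By \eqref{sup} we have $\|A(s)\|\ll|s|$ and $\|\Phi(s)\|\ll1$ for $\frac12\le\sigma\le2$. Since $m\ne0$, \eqref{unf} shows that $A(s)$ is orthogonal to the constants when $k=0$. Let $A^\flat(s)$ be the projection of $A(s)$ to the spectral subspace of $-\Delta_k$ belonging to $[1/4,\infty)$. Then
\begin{multline}
\langle P(s),\Phi(s)\rangle=\left\langle(\Delta_k+s(1-s))^{-1}A^\flat(s),\Phi(s)\right\rangle\\
+\sum_j\frac{\langle A(s),f_j\rangle\langle f_j,\Phi(s)\rangle}{\theta_j^2-(s-\frac12)^2}.\label{res}
\end{multline}

For real $u$ and $\sigma\ge\frac12+\epsilon$ we have
\[\left|(s-\tfrac12)^2+u^2\right|=\left|s-\tfrac12+iu\right|\left|s-\tfrac12-iu\right|\ge\epsilon\left|s-\tfrac12\right|\gg|s|.\]
So the first term on the right-hand side of \eqref{res} is holomorphic for $\sigma>\frac12$, and it is $O(1)$ for $\frac12+\epsilon\le\sigma\le2$.

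By \eqref{unf} and $K_{\theta_j}(y)\ll y^{-1/2}e^{-y}$ we have
\[\langle A(s),f_j\rangle\ll|s||a_j|,\qquad\langle f_j,\Phi(s)\rangle\ll|a_j'|.\]
The corresponding denominator in \eqref{res} is $\gg|s|^2$ for $\sigma\ge\frac12+\theta_j+\epsilon$. Solving \eqref{gs} for $\mathcal Z(s)$ we get the required decomposition.
\end{proof}

\begin{lemma}\label{lem:major}
Let $\alpha=b/r+\beta$, where $\gcd(b,r)=1$, $1\le r\le x$ and $|\beta|\le1$. Then
\[\Sigma(\alpha)\ll x^{1+\epsilon}\left(r(1+|\beta|x)+x^{1/3}\right).\]
\end{lemma}

\begin{proof}
Let $H=1+|\beta|x$ and
\[F(s)=\int_0^\infty w(u)e(\beta xu)u^{2s-1}\,du.\]
This function is entire and decays rapidly in vertical strips. Plancherel's theorem, applied to the integrand and its first two derivatives in the variable $\log u$, gives
\[\int_{-\infty}^\infty|F(s)|^2\Big(1+\frac{|\tau|}H\Big)^4d\tau\ll1\qquad\text{for }\tfrac12\le\sigma\le2.\]
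By Cauchy's inequality it follows that
\[\int_{-\infty}^\infty|F(s)||s|^{1/2}\,d\tau\ll H,\qquad\int_{-\infty}^\infty|F(s)||s|^{-1/2}\,d\tau\ll\log2H.\]

By \eqref{encode} and Mellin inversion, $\Sigma(\alpha)$ is the sum over $k=0,1$ of
\[\frac r{\pi i}\int_{(2)}F(s)\,x^{2s}\mathcal Z(s)\,ds.\]
We use Lemma \ref{lem:zeta}, and move the line of integration to $\sigma=\frac12+\epsilon$ for $\mathcal Z^\flat$, and to $\sigma=\frac12+\theta_j+\epsilon$ for $\mathcal Z_j$. This gives
\[\Sigma(\alpha)\ll x^{1+\epsilon}\Big(rH+r\sum_j|a_ja_j'|x^{2\theta_j}\Big).\]
We have $x^{2\theta_j}\le r^{6\theta_j}(1+x/r^3)^{7/32}$. By Lemma \ref{lem:dens}, the second term in the bracket is therefore
\[\ll x^\epsilon r\left(1+x/r^3\right)^{1/3}\ll x^\epsilon\left(r+x^{1/3}\right).\qedhere\]
\end{proof}

\subsection{Completion of the proofs.}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Dirichlet's theorem we can write $\alpha=b/r+\beta$ with $\gcd(b,r)=1$, $1\le r\le L$ and $|\beta|\le1/(rL)$. If $r>V$, then \eqref{goal} follows from Lemma \ref{lem:minor}. If $r\le V$, then $r(1+|\beta|x)\le2V$. Since also $x^{1/3}\le V$, in this case \eqref{goal} follows from Lemma \ref{lem:major}. We saw in Section 2 that \eqref{goal} implies the theorem.
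\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(i) There are real numbers $\lambda,\lambda'$ such that for the integers $0\le c\le x$ the characteristic function of the condition $\alpha c\in I$ equals
\[\lfloor\alpha c+\lambda\rfloor-\lfloor\alpha c+\lambda'\rfloor.\]
Consider all triples $(\alpha,\lambda,\lambda')\in\RR^3$ for which each of these integer parts keeps its value. They form a bounded convex polytope with nonempty interior. By Cramer's rule its vertices are rational points with denominators $O(x)$. The barycentre of four affinely independent vertices is an interior point. So we may assume that $\alpha$ is rational, with denominator $M\ll x^4$.

The function $u\mapsto\lfloor u+\lambda\rfloor-\lfloor u+\lambda'\rfloor$ on $M^{-1}\ZZ/\ZZ$ is $O(1)$, and it is constant on an arc and on its complement. Hence the absolute values of its Fourier coefficients have sum $O(\log2M)$. We apply Theorem \ref{thm:main} to each character.

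(ii) The sequence $f(T^cx_0)$ is a uniform limit of finite linear combinations of sequences $e(\alpha c)$ in the case of a rotation, and of sequences $\mathbf 1_{\alpha c\in I}$ in the Sturmian case. So by Theorem \ref{thm:main} and part (i), for every $\delta>0$ the sum is at most
\[\delta\sum_{c\le x}|\Kl(c)|+O_{f,T,x_0,\delta}\left(x^{\frac{85}{86}+\epsilon}\right)\]
in absolute value. The lower bound in \eqref{FM} gives the assertion.

(iii) Let $R(\alpha)=\sum_{c\le x}\Kl(c)e(\alpha c)$. By Parseval's identity the left-hand side equals
\[\int_0^1|R(\alpha)|^4\,d\alpha\le\sup_\alpha|R(\alpha)|^2\sum_{c\le x}\Kl(c)^2.\]
By Theorem \ref{thm:main} and \eqref{weil1} this is $\ll x^{3-\frac1{43}+\epsilon}$.
\end{proof}

\end{document}
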